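\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\M}{\operatorname{M}}
\newcommand{\Hf}{\operatorname{H}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\sH}{\mathsf H}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A rigidity theorem for lozenge and domino tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Product formulas for tiling numbers are usually found and proved for one family of regions at a time. We give a numerical criterion that can be tested on any simply connected region, and a single product formula for all regions that satisfy it. For lozenge tilings, the criterion says that the region has as many pairs of collinear sides as its number of reflex corners allows. It coincides with Katz's rigidity condition for local systems, and the formula is produced by Katz's algorithm. A parallel theorem holds for domino tilings. The theorems of MacMahon and of Cohn, Larsen and Propp, the Aztec diamond theorem, and several later enumerations are special cases, and we obtain a new eight-parameter extension of MacMahon's formula. The proof rests on a shuffling lemma for modules over a quantum torus.
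\end{abstract}

\maketitle

\section{Introduction}

For an integer $n$, let
\[
\Hf_q(n)=\prod_{i=1}^{|n|-1}(1-q^i)^{|n|-i}
\]
be the $q$-hyperfactorial of $|n|$. By MacMahon's count of boxed plane partitions \cite{Mac}, the lozenge tilings of a hexagon with sides $a,b,c,a,b,c$ have volume generating function
\begin{equation}\label{Maceq}
\frac{\Hf_q(a)\Hf_q(b)\Hf_q(c)\Hf_q(a+b+c)}{\Hf_q(a+b)\Hf_q(b+c)\Hf_q(c+a)}.
\end{equation}

The formula of Cohn, Larsen and Propp \cite{CLP} for a dented semihexagon is of the same kind. So are the formulas for hexagons whose boundary is damaged by a bowtie \cite{CK}, a shamrock \cite{LaiSham}, three bowties \cite{LaiBow} or two ferns \cite{CL}. Up to a power of $2$, so are the formulas for domino tilings of Aztec diamonds \cite{EKLP} and cruciform regions \cite{Ciu}. Each of these has its own proof. The shuffling theorem of Lai and Rohatgi \cite{LR} and its successors \cite{Byun,Ful,BL,LaiSnow} give products for certain \emph{ratios} of tiling numbers, and so relate some of the formulas to one another. They do not say which regions have a product formula in the first place. Lai \cite[Problems 1 and 2]{LaiProb} asked for more such regions, and for a characterization.

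In this paper we prove a general criterion. In its simplest form it reads as follows. Let $R$ be a tileable simply connected polygon on the triangular lattice whose angles are $120^\circ$ or $300^\circ$, and suppose that it has $s$ reflex corners.
\begin{quote}
\emph{At most $\binom{s+1}{2}$ pairs of sides of $R$ are collinear. If this bound is attained, then the volume generating function of $R$ is an explicit ratio of products of $q$-hyperfactorials.}
\end{quote}
The case $s=0$ is (\ref{Maceq}). Theorem \ref{lozenge} is the full statement, and Theorem \ref{domino} is its counterpart for dominoes. Both come from the evaluation of an interpolation determinant attached to an arbitrary rigid configuration of three or four flags (Theorem \ref{detthm}). The regions listed above satisfy the criterion (Section \ref{last}), and so does a family that appears to be new (Corollary \ref{newcor}). We prove that the criterion is sufficient. Its necessity, in the sense explained in Section \ref{last}, remains open.

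Several ideas in the proof come from other subjects. The closest earlier work is that of Okounkov \cite{Ok} and Okounkov and Rains \cite{OR}. Building on \cite{KO}, they attach to a polygon a module over a noncommutative plane, and they interpret the motion of its sides as a discrete Painlev\'e dynamics. Our determinants are $\tau$-functions of the type studied by Arinkin and Borodin \cite{AB}. The rigidity condition and the reduction algorithm are due to Katz \cite{Katz}; see \cite{SY} for a $q$-analogue. Oshima \cite{Osh} used the algorithm to write connection coefficients of rigid differential equations as products of gamma functions. Our passage from a region to a configuration of flags is an instance of the coherent--constructible correspondence \cite{FLTZ}, and vector bundles were related to lozenge tilings in \cite{CN}.

\section{Rigidity theorems}

We treat two lattices together. On the triangular lattice we put $r=3$ and color the up-pointing unit triangles black. We use the coordinates $y_1,y_2,y_3$, with sum $0$, in which $y_1$ is the height and the black triangles are the sets $\{y_i\ge c_i\text{ for all }i\}$ with $c_i\in\Z$ and $c_1+c_2+c_3=-1$. On the square lattice we put $r=4$ and use the checkerboard coloring in which $[0,1]^2$ is black. The lattice point $(x_1,x_2)$ gets the coordinates
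\[
y_1=\Big\lfloor\frac{x_1+x_2}2\Big\rfloor,\quad
y_2=\Big\lfloor\frac{x_2-x_1+1}2\Big\rfloor,\quad
y_3=\Big\lfloor\frac{-x_1-x_2}2\Big\rfloor,\quad
y_4=\Big\lfloor\frac{x_1-x_2+1}2\Big\rfloor .
\]
Unit triangles and unit squares are called \emph{cells}.

A \emph{region} is a finite union of cells whose interior is connected and simply connected. Its boundary may touch itself at a lattice point, as at the center of a bowtie. Such a point counts as several distinct vertices, so that the region is a closed disc. A region is \emph{reduced} if each of its cells has at least two neighbors in it. Removing forced tiles turns any tileable region into a union of reduced ones.

Let $\partial_\bullet R$ be the union of the boundary edges of $R$ that belong to black cells of $R$, and let $d+1$ be the number of its arcs. Let $R_{i,c}$ be the union of those vertices, edges and cells of $R$ all of whose vertices satisfy $y_i>c$. Write $N_i(c)$ for the number of components of $\partial_\bullet R\cup R_{i,c}$. A pair $\ell=(i,c)$ with
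\[
m_\ell:=N_i(c)-N_i(c-1)\ne0
\]
is a \emph{line} of the $i$th \emph{family}, with \emph{position} $\lambda_\ell=c$ and \emph{multiplicity} $m_\ell$. We will see that for a reduced region the multiplicities are positive, and add up to $d$ in each family.

\begin{rmk}[A geometrical interpretation]\label{sides}
For a reduced region on the triangular lattice, $m_{(i,c)}$ is the number of sides of $R$ on the line $y_i=c$. Here a corner of $240^\circ$ counts as an extra side of length zero, in the direction not used by its two sides. Counting angles gives $d=s+2$, where $s$ is the number of reflex corners.
\end{rmk}

Consider $r$ families of pairs $(\lambda_\ell,m_\ell)$, each of total multiplicity $d$. We call this collection, or a region that gives rise to it, \emph{rigid} if
\begin{equation}\label{rigid}
\sum_\ell m_\ell^2=(r-2)d^2+2 .
\end{equation}
For $r=3$ this says that $\sum_\ell\binom{m_\ell}2=\binom{d-1}{2}$.

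We attach a product $F_q(\lambda)$ to each rigid collection. If $d=1$, then $F_q(\lambda)=1$. Otherwise choose in the $i$th family a pair $(a_i,m_i)$ of largest multiplicity, called the \emph{pivot}, and put
\[
\theta=a_1+\dots+a_r,\qquad k=m_1+\dots+m_r-(r-2)d .
\]
Replace each pivot by $(a_i-\theta,m_i-k)$, and discard it if $m_i=k$. Then add $(r-2)\theta$ to all positions in the first family. Pairs that happen to acquire equal positions are not merged. With $\lambda'$ denoting the new collection, we define
\begin{equation}\label{algorithm}
F_q(\lambda)=\Hf_q(\theta)^k\ \prod_{i=1}^r\ \prod_{\substack{\ell\text{ in family }i\\ \ell\text{ not the pivot}}}
\left(\frac{\Hf_q(\lambda_\ell-a_i+\theta)}{\Hf_q(\lambda_\ell-a_i)}\right)^{m_\ell}\cdot F_q(\lambda').
\end{equation}
Since $\sum m_\ell^2\le d(m_1+\dots+m_r)$, condition (\ref{rigid}) gives $k>0$. Expanding the squares shows that the new collection satisfies (\ref{rigid}) with $d-k$ in place of $d$. It is part of the theorems below that no multiplicity ever becomes negative, so that the recursion reaches $d=1$.

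View the lozenge tilings of $R$ as stacks of unit cubes, and let $\M_q(R)$ be their generating function by the number of cubes above the lowest tiling.

\begin{thm}[Rigidity Theorem for lozenges]\label{lozenge}
Every reduced region $R$ on the triangular lattice satisfies $\sum_\ell m_\ell^2\le d^2+2$. If equality holds and $R$ has a tiling, then
\[
\M_q(R)=F_q(\lambda).
\]
\end{thm}

We weight domino tilings so that turning two horizontal dominoes around the point $(x_1,x_2)$ into two vertical ones multiplies the weight by $t$ if $x_1+x_2$ is even, and by $tq$ if it is odd. Up to a change of variables, this records the rank and the number of vertical dominoes, as in \cite{EKLP}. Let $\M_{q,t}(R)$ be the sum of the weights.

\begin{thm}[Rigidity Theorem for dominoes]\label{domino}
Every reduced region $R$ on the square lattice satisfies $\sum_\ell m_\ell^2\le 2d^2+2$. If equality holds and $R$ has a tiling, then, up to a monomial,
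\[
\M_{q,t}(R)=F_q(\lambda)\prod_{j\in\Z}(1+tq^j)^{b_j}
\]
for some integers $b_j\ge0$. In particular $R$ has $2^{b}F_1(\lambda)$ tilings, where $2b$ is the difference between the largest and the smallest number of vertical dominoes in a tiling.
\end{thm}

We now state the determinant evaluation behind both theorems. Let
\[
\cO=\Z[q^{\pm1}]\quad(r=3),\qquad
\cO=\Z\big[q^{\pm1},z^{\pm1},(1-zq^j)^{-1}: j\in\Z\big]\quad(r=4).
\]
This is a unique factorization domain. Define $(x;q)_n$ for all $n\in\Z$ by $(x;q)_0=1$ and $(x;q)_{n+1}=(1-q^nx)(x;q)_n$. For $y\in\Z^r$ with $|y|:=\sum y_i\le0$, put
\[
\cP(y)=\big\{x^{y_1}(x;q)_{y_2}(zx;q^{-1})_{y_4}\,f(x):\ f\in\cO[x],\ \deg f<-|y|\big\},
\]
where the factor containing $z$ is omitted if $r=3$. Let $\cP$ be the union of all the $\cP(y)$, and $\cP_i^j$ the union of those with $y_i\ge j$. Each $\cP_i^j/\cP_i^{j+1}$ is free of rank one, and the sequence
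\begin{equation}\label{CRT}
0\to\cP(y)\to\cP\to\bigoplus_{i=1}^r\cP/\cP_i^{y_i}\to0\qquad(|y|\le0)
\end{equation}
is exact. Indeed, for $b\ll0$ we may view $\cP(b,\dots,b)$ as the binary forms of a fixed degree. The $r$ conditions then ask for divisibility by $r$ forms that are pairwise coprime over every residue field of $\cO$, and the Chinese remainder theorem applies.

Let $V\cong\Z^d$ be given with $r$ decompositions $V=\bigoplus_{\ell\text{ in family }i}E_\ell$, where $E_\ell$ has rank $m_\ell>0$. An integer vector $v=(v_\ell)$ defines a map
\[
\rho_v:\ V\otimes\cP\longrightarrow\bigoplus_{i}\ \bigoplus_{\ell\text{ in family }i}E_\ell\otimes\cP/\cP_i^{v_\ell}.
\]
By (\ref{CRT}), its restriction $V\otimes\cP(b,\dots,b)\to\bigoplus E_\ell\otimes\cP_i^b/\cP_i^{v_\ell}$ has the same kernel and cokernel for $b\ll0$. If $\sum m_\ell v_\ell=0$, this restriction is a square matrix. We denote its determinant by $Z(v)$; it is well defined up to a unit of $\cO$, and $Z(0)$ is a unit.

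\begin{thm}\label{detthm}
Let the integers $\lambda_\ell$ be distinct within each family, with $\sum m_\ell\lambda_\ell=0$. Assume that
\begin{enumerate}
\item the multiplicities satisfy (\ref{rigid});
\item the only endomorphisms of $V\otimes\C$ that preserve all the subspaces $V_i(c)$ are the scalars, where $V_i(c)$ is the sum of the $E_\ell$ in family $i$ with $\lambda_\ell\le c$;
\item $Z(\lambda)$ does not vanish identically at $q=1$.
\end{enumerate}
Then $Z(\lambda)$ equals $F_q(\lambda)$ up to a unit of $\cO$ and a nonzero rational constant.
\end{thm}

The product of the $r$ flag varieties has dimension $\frac12(rd^2-\sum m_\ell^2)$. Under (2), the $GL_d$-orbit of our flags has dimension $d^2-1$. Hence (2) implies
\begin{equation}\label{ineq}
\sum_\ell m_\ell^2\le(r-2)d^2+2,
\end{equation}
with equality exactly when the orbit is open. This explains the word `rigid'.

\section{A new enumeration}

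We first evaluate (\ref{algorithm}) in a basic case. Let $r=3$. Suppose that the first family consists of $(\alpha,d-1)$ and $(\alpha',1)$, that the others consist of positions $\beta_1,\dots,\beta_d$ and $\gamma_1,\dots,\gamma_d$ of multiplicity one, and that $\sum m_\ell\lambda_\ell=0$. One step of the recursion removes $\beta_1$ and $\gamma_1$, lowers the multiplicity of $\alpha$, and replaces $\alpha'$ by $\alpha'+\theta$. Induction on $d\ge2$ gives
\begin{equation}\label{hyper}
F_q(\lambda)=\frac{\prod_{i,j}\Hf_q(\alpha+\beta_i+\gamma_j)}
{\Hf_q(\alpha-\alpha')\prod_{i<j}\Hf_q(\beta_i-\beta_j)\Hf_q(\gamma_i-\gamma_j)} .
\end{equation}
These are the multiplicities of a hexagon with $d-2$ triangular dents in its base. Thus (\ref{hyper}) is the volume generating function for the regions of Cohn, Larsen and Propp, and for $d=2$ it is (\ref{Maceq}).

Now let $a,b,c,e,h,x,x',y,y'$ be positive integers with
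\[
x\ge y,\qquad x'\ge y',\qquad h=b+c+e+(x-y)+(x'-y').
\]
Draw a down-pointing triangle of side $a$ and, below it, an up-pointing triangle $T$ of side $h$ with the same apex. Extend the horizontal side of the first triangle by $x$ to the left and $x'$ to the right. Extend the base of $T$ by $y$ to the left and $y'$ to the right. The two extended segments are the north and south sides of a lattice hexagon. Remove from this hexagon the triangle of side $a$, and also triangles of sides $b$, $c$, $e$ at the top, left and right corners of $T$. The resulting region $R$ has a bowtie hanging from its north side and two dents in its south side.

\begin{cor}\label{newcor}
Writing $\Hf$ for $\Hf_q$, we have
\begin{align*}
\M_q(R)={}&\frac{\Hf(h)^3\Hf(a)^2\Hf(b)\Hf(c)\Hf(e)\Hf(y)\Hf(y')\Hf(a+h+x)\Hf(a+h+x')}
{\Hf(a+h)^2\Hf(h-b)\Hf(h-c)\Hf(h-e)\Hf(h+y)\Hf(h+y')\Hf(a+x)\Hf(a+x')}\\
&\times\frac{\Hf(x-y)\Hf(x'-y')\Hf(c+x)\Hf(e+x')\Hf(a+h-c-e)}{\Hf(a+b)\Hf(c+y)\Hf(e+y')}\\
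&\times\frac{\Hf(a+h+y-e)\Hf(a+h+y'-c)\Hf(a+h+x+x')\Hf(a+h+y+y')}
{\Hf(a+h+x-e)\Hf(a+h+x'-c)\Hf(a+h+x+y')\Hf(a+h+x'+y)} .
\end{align*}
\end{cor}

\begin{proof}
Tilings correspond to disjoint paths of lozenges from the north side and the base of the bowtie to the south side. Let the paths that start to the right of the bowtie take all their southeast steps first, and let the others take all their southwest steps first. This gives a tiling.

With the origin at the common apex, the three families are
\begin{gather*}
(-h,3),\ (a,2),\ (-b,1);\\
(0,3),\ (h-e,1),\ (-a-x,1),\ (h+y',1);\\
(0,3),\ (h-c,1),\ (-a-x',1),\ (h+y,1).
\end{gather*}
Here $d=6$ and $\sum m_\ell^2=38$, so Theorem \ref{lozenge} applies. The first step of (\ref{algorithm}) has $\theta=-h$ and $k=3$, and gives the first fraction. What remains is (\ref{hyper}) with $d=3$, $\alpha=a-h$ and $\alpha'=-b-h$, which gives the other two.
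\end{proof}

For example, let $h=4$ and $x=2$, and let the other parameters equal $1$. At $q=1$ the formula gives $450$. This agrees with the Lindstr\"om--Gessel--Viennot determinant, whose rows are $(10,5,1,0)$, $(5,10,5,0)$, $(0,3,3,0)$ and $(0,5,10,5)$.

\section{Proof of the main theorems}

Lemmas \ref{local}--\ref{kast} reduce the two tiling theorems to Theorem \ref{detthm}. Lemmas \ref{shuffle} and \ref{katz} evaluate an analogue of $Z$ in which the positions are generic rather than integral. Lemma \ref{deform} shows that $Z$ is a limit of such an analogue. This determines $Z$ up to one unknown factor, which we identify by working at roots of unity.

\medskip

Let $R$ be a reduced region, and let $(\cC,\delta)$ be the cellular cochain complex of the pair $(R,\partial_\bullet R)$. Its basis consists of the vertices of $R$ not on $\partial_\bullet R$, the edges of the white cells of $R$, and the cells of $R$. We orient the edge $e$ between a white cell $w$ and a black cell $b$ so that $\delta e=w-b$, where $b$ is read as $0$ if it lies outside $R$.

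For a vertex, edge or cell $\sigma$, let $\mu_i(\sigma)$ be the minimum of $y_i$ over its vertices. On both lattices, $|\mu|=0$ for a vertex, $|\mu|=-1$ for a black cell, and $|\mu|=1-r$ for a white cell. An edge has the same $\mu$ as the black lattice cell that it borders. Let $\mathbf e_i$ be the $i$th unit vector, with indices modulo $r$. The neighbors of a white cell with $\mu=y$ have $\mu=y+\mathbf e_i$ if $r=3$, and $\mu=y+\mathbf e_i+\mathbf e_{i+1}$ if $r=4$. The basis elements with $\mu_i\le c$ span a subcomplex $\cC_i(c)$.

\begin{lem}\label{local}
The subquotient of $\cC$ spanned by the basis elements with prescribed values of $\mu_i$ and $\mu_{i+1}$ has cohomology only in degree $1$, over any field.
\end{lem}

\begin{proof}
In the lattice, the prescribed values are taken by one black cell $b$, its $r$ edges, one neighbor $w_0$ of $b$, and the $r-2$ vertices of $b$ not on $w_0$. The cell $w_0$ and its common edge with $b$ either both occur in $\cC$ or both do not, and they cancel. If $b$ lies in $R$, it has a neighbor in $R$ other than $w_0$, so it is a coboundary. Thus $H^2=0$.

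Let $f$ be a $0$-cocycle. On the triangular lattice, a vertex not on $\partial_\bullet R$ belongs to at least two white cells of $R$, because $R$ is reduced. In our subquotient one of these is a neighbor of $b$, and its common edge with $b$ forces $f=0$ at that vertex.

On the square lattice, let $w_1,w_2,w_3$ be the other neighbors of $b$, with $w_2$ opposite $w_0$. Every vertex in the subquotient is a corner of one of these that lies in $R$. The edges of $w_1$ and $w_3$ force $f=0$ at their corners. If $w_2$ lies in $R$, it has two neighbors there, so one of its two corners on $b$ is shared with another cell of $R$. That corner lies on $\partial_\bullet R$ or is a corner of $w_1$ or $w_3$. The edge of $w_2$ then forces $f=0$ at the other corner too.
\end{proof}

It follows that $\cC$, $\cC_i(c)$ and $\cC/\cC_i(c)$ have cohomology only in degree $1$, over any field. Hence
\[
V_i(c):=H^1(\cC_i(c))\ \subseteq\ V:=H^1(\cC)
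\]
are filtrations with free quotients. Since $\cC_i(c)$ is the cochain complex of a disc relative to $\partial_\bullet R\cup R_{i,c}$, the rank of $V_i(c)$ is $N_i(c)-1$. So $V$ has rank $d$, and we may split the $i$th filtration into summands $E_\ell$ of ranks $m_\ell$.

We can now justify Remark \ref{sides}. On the triangular lattice, the subquotient in Lemma \ref{local} belongs to a lattice point $p$. Each vertex of $R$ at $p$ contributes to the rank of $H^1$ the number of neighbors of $b$ among its cells, minus $1$ if $b$ is among them, and minus $1$ if the vertex is not on $\partial_\bullet R$. The contribution is $1$ for a corner of $120^\circ$ or $300^\circ$ with sides in the directions $i$ and $i+1$. It is also $1$ for a corner of $240^\circ$ with either of the other two pairs of directions. In all other cases it is $0$. Summing along the line $y_i=c$, we count exactly one end of each side on this line, and each $240^\circ$ corner on it with no side in direction $i$.

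\begin{lem}\label{brick}
An endomorphism $\phi$ of $V\otimes\C$ that preserves all the $V_i(c)$ is a scalar.
\end{lem}

\begin{proof}
We first lift $\phi$ to $\cC\otimes\C$, using the description of toric bundles by filtrations \cite{Kly}. Let $S=\mathbb P^2$ if $r=3$ and $S=\mathbb P^1\times\mathbb P^1$ if $r=4$, with toric divisors $D_1,\dots,D_r$ in cyclic order. Replace each basis element $\sigma$ of $\cC$ by the line bundle of the divisor $-\sum\mu_i(\sigma)D_i$. Then $\delta$ and the natural inclusions define a torus-equivariant complex $\mathcal L$.

The fiber of $\mathcal L$ at $D_i\cap D_{i+1}$ is a direct sum of the complexes in Lemma \ref{local}. The set of points where a fiber has cohomology outside degree $1$ is closed and invariant and contains no fixed point, so it is empty. Hence the only cohomology sheaf of $\mathcal L$ is a vector bundle $\mathcal E$. On the chart $\C\times\C^\times$ belonging to $D_i$, the weight spaces of sections of $\mathcal E$ are the spaces $V_i(c)\otimes\C$. So $\phi$ acts on $\mathcal E$ away from the fixed points, and therefore everywhere.

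On $\mathbb P^2$ our line bundles have degrees $0,1,2$. On $\mathbb P^1\times\mathbb P^1$ they have bidegrees $(0,0)$, $(1,-1)$, $(1,0)$, $(2,1)$. In both cases all higher Ext groups between them vanish. For bounded complexes with this property, every morphism in the derived category comes from a chain map (see \cite{Bei}). Taking the torus-invariant part of such a chain map, we get a chain map of $\cC\otimes\C$ that induces $\phi$ and preserves every $\cC_i(c)$. We call it $\phi$ as well.

Comparing values of $\mu$, we see three things. For a white cell, $\phi(w)=c_ww$. For a black cell, $\phi(b)$ is a combination of $b$ and its neighbors. Finally, $\phi$ preserves the span of the edges of each black lattice cell. If $b$ lies in $R$, the coboundary of any combination of its edges has coefficient sum zero. Applying this to $\delta\phi(e)=c_ww-\phi(b)$ shows that $c_w$ is the same for all neighbors $w$ of $b$.

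As $R$ is connected, we may subtract a scalar and assume that all $c_w=0$. Now $\delta\phi(e)=-\phi(b)$ for each edge $e$ of $b$, and $\delta$ is injective on the span of these edges. So $\phi(e)$ depends only on $b$, and it is zero if $b$ lies outside $R$. The coefficients of a $1$-cocycle add up to zero around each black cell of $R$. Therefore $\phi$ kills all $1$-cocycles.
\end{proof}

\begin{lem}\label{kast}
If $R$ has a tiling, then $\sum m_\ell\lambda_\ell=0$. Up to a unit of $\cO$, the determinant $Z(\lambda)$ equals $\M_q(R)$ if $r=3$, and $\M_{q,-z}(R)$ if $r=4$.
\end{lem}

\begin{proof}
By (\ref{CRT}) we have an exact sequence of complexes
\[
0\to\bigoplus_\sigma\sigma\otimes\cP(\mu(\sigma))\to\cC\otimes\cP\to
\bigoplus_i\bigoplus_\sigma\sigma\otimes\cP/\cP_i^{\mu_i(\sigma)}\to0 .
\]
After lifting a generator of each $\cP_i^j/\cP_i^{j+1}$ to $\cP_i^j$, the $i$th summand on the right becomes $\bigoplus_j(\cC/\cC_i(j))\otimes\cO$. So the last two complexes have cohomology only in degree $1$, where the induced map is $\rho_\lambda$. Hence $\ker\rho_\lambda$ and $\operatorname{coker}\rho_\lambda$ are $H^1$ and $H^2$ of the first complex.

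In the first complex, a vertex contributes rank $0$, an edge or a black cell rank $1$, and a white cell rank $r-1$. Take a white cell with $\mu=y$, and put $\alpha=q^{y_2}$ and $\beta=zq^{-y_4}$. Up to a common factor, the generators belonging to its edges are
\[
x,\ \ 1-\alpha x,\ \ 1\quad(r=3),\qquad
x(1-\alpha x),\ \ 1-\alpha x,\ \ 1-\beta x,\ \ x(1-\beta x)\quad(r=4).
\]
For $r=4$ these are the top, left, bottom and right edges. The generators span $\cP(y)$, and they satisfy a single relation, with coefficients
\[
(\alpha,1,-1)\qquad\text{or}\qquad(\beta,-1,1,-\alpha).
\]
Thus the first complex has the cohomology of a map $\cO^{\text{white cells}}\to\cO^{\text{black cells}}$, namely the adjacency matrix with these weights. This matrix is square, since $R$ has a tiling. Comparing the ranks of kernel and cokernel gives $\sum m_\ell\lambda_\ell=0$. The determinant of the matrix and $Z(\lambda)$ both generate the zeroth Fitting ideal of $\operatorname{coker}\rho_\lambda$, so they agree up to a unit.

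The terms of this determinant correspond to tilings, and any two tilings are connected by flips \cite{Thu}. For $r=3$, a flip is a $3$-cycle and multiplies the term by $q$, always in the same direction, which we take to be that of adding a cube. For $r=4$, a flip is a transposition. A flip from horizontal to vertical at $(x_1,x_2)$ multiplies the term by $-z$ or $-zq$, according as $x_1+x_2$ is even or odd.
\end{proof}

\medskip

We turn to Theorem \ref{detthm}. Let $K$ be the field generated by $\cO$ and $q^{1/2}$, and let $\K=K((\eps))$. Let $U\subset\K^\times$ be the group generated by $\cO^\times$, $q^{1/2}$ and $1+\eps K[[\eps]]$, and let $G=q^{\Z}(1+\eps K[[\eps]])$.

An \emph{end} is a $\K$-vector space $H$ with a decreasing, exhaustive, separated and complete filtration $(H^j)_{j\in\Z}$ and two invertible operators with $YX=qXY$, subject to the following conditions.
\begin{enumerate}
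\item $XH^j=H^{j+a}$ and $YH^j=H^{j+b}$ for a primitive vector $n=(a,b)\in\Z^2$, the \emph{direction}.
\item The spaces $\gr^j=H^j/H^{j+1}$ have a finite dimension $m\ge0$, the \emph{multiplicity}.
\item $q^{-ab/2}X^{-b}Y^{a}$ acts on $\gr^j$ as the scalar $-q^{1/2}p(j)$, where $p(j)=q^jp(0)\in U$ is the \emph{position}.
\end{enumerate}
We may replace $X,Y$ by the two monomials $q^{\alpha\beta/2}X^\alpha Y^\beta$ given by the rows of a matrix in $SL_2(\Z)$. This transforms the directions by $SL_2(\Z)$ and leaves the positions unchanged.

A \emph{system} consists of finitely many ends $H_\ell$ and a subspace $W\subseteq\bigoplus H_\ell$, stable under $X^{\pm1}$ and $Y^{\pm1}$, such that the maps
\[
\rho_v:W\to\bigoplus_\ell H_\ell/H_\ell^{v_\ell}
\]
have finite-dimensional kernel and cokernel. We call $v$ \emph{balanced} if $\rho_v$ has index zero.

Choose volume forms on the spaces $\gr^jH_\ell$ that $X$ and $Y$ preserve up to $U$. To do so, transport one form by a monomial that raises $j$ by one, and use (3). For $u\ll0$ the map $\rho_u$ is onto. For balanced $v\ge u$, let
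\[
\tau(v)=\det\Big(\ker\rho_u\to\bigoplus_\ell H_\ell^{u_\ell}/H_\ell^{v_\ell}\Big),
\]
computed in a fixed basis of $\ker\rho_u$. Changing $u$ or the basis multiplies $\tau$ by a constant, up to sign. We write $f\simeq g$ if $f(v)$ and $g(v)\,c\prod c_\ell^{v_\ell}$ agree up to $U$ for all balanced $v$, for some constants $c,c_\ell\in\K^\times$. Then $\tau$ is well defined up to $\simeq$. Applying $X$ or $Y$ gives the following property.
\begin{equation}\label{transl}
\text{\emph{Translating $v$ by $(a_\ell)_\ell$ or by $(b_\ell)_\ell$ multiplies $\tau$ by a constant, up to $U$.}}
\end{equation}

From now on $p_\ell$ denotes the function $v\mapsto p_\ell(v_\ell)$. Fix a function $\sH:U\setminus q^\Z\to\K^\times$ with
\[
\sH(qs)\,\sH(s/q)=(1-s)\,\sH(s)^2 .
\]
If $s$ is a monomial in the $p_\ell$ with values outside $q^\Z$, then $\sH(s)$ is independent of this choice up to $\simeq$, and $\sH(1/s)\simeq\sH(s)$. If $s$ has values in $z^{\pm1}G$, then $1-s\in U$ and so $\sH(s)\simeq1$.

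The next lemma reverses the direction of one end, much as the shuffling theorem of \cite{LR} reverses the orientation of a dent. The change of variables in its proof is a quantum cluster mutation \cite{FG}.

\begin{lem}[Shuffling Lemma]\label{shuffle}
Let $0$ be an end of a system, and put $\kappa_\ell=\max(\det(n_0,n_\ell),0)$. Assume that no argument of $\sH$ in (\ref{shuffleeq}) lies in $q^\Z$. Then there is a system with ends indexed by the same set, in which, for $\ell\ne0$,
\begin{align*}
n_0'&=-n_0, & v_0'&=-v_0, & p_0'&=p_0^{-1}, & m_0'&=\textstyle\sum_\ell\kappa_\ell m_\ell-m_0,\\
n_\ell'&=n_\ell+\kappa_\ell n_0, & v_\ell'&=v_\ell+\kappa_\ell v_0, & p_\ell'&=p_\ell\,p_0^{\kappa_\ell}, & m_\ell'&=m_\ell .
\end{align*}
The map $v\mapsto v'$ matches the balanced vectors of the two systems, and
\begin{equation}\label{shuffleeq}
\tau'(v')\simeq\tau(v)\prod_{\ell\ne0,\ n_\ell=n_0}\sH(p_\ell/p_0)^{m_\ell}\prod_{n_\ell=-n_0}\sH(p_\ell p_0)^{-m_\ell}.
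\end{equation}
\end{lem}

\begin{proof}
We may assume that $n_0=(0,1)$, so that $\kappa_\ell=\max(-a_\ell,0)$. Put
\[
p=p_0(0),\qquad S=1+q^{1/2}pX,\qquad Y'=S^{-1}Y,\qquad H^*=\bigoplus_{\ell\ne0}H_\ell .
\]
Then $Y'X=qXY'$ wherever $S$ is invertible. On $\gr^jH_\ell$, the operator $S$ acts as
\begin{itemize}
\item $1$, if $a_\ell>0$;
\item $q^{1/2}pX$, if $a_\ell<0$;
\item the scalar $S_j=1-p/p_\ell(j)$, if $n_\ell=n_0$;
\item the scalar $S_j=1-qp\,p_\ell(j)$, if $n_\ell=-n_0$.
\end{itemize}
By completeness, $S$ is invertible on $H^*$. With the operators $X,Y'$, each $H_\ell$ with $\ell\ne0$ is an end of direction $n_\ell'$, and its position at $j$ is $p_\ell(j)p^{\kappa_\ell}$.

The map $W\to H_0/H_0^j$ is onto for $j\ll0$, and hence, by applying $Y$, for all $j$. Let $W_0$ be its kernel for $j=0$. The space $W_0\cap H_0$ is finite-dimensional and stable under $Y$, which raises the filtration, so it is zero. We may therefore regard $W_0$ as a subspace of $H^*$. Its maps to the quotients $\bigoplus_{\ell\ne0}H_\ell/H_\ell^{v_\ell}$ have finite-dimensional kernel and cokernel.

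Since $S$ kills $\gr^0H_0$, the operator $Y'^{-1}=Y^{-1}S$ preserves $W_0$. The subspace $Y'^{-1}W_0$ has the same finiteness property as $W_0$, so it has finite codimension in $W_0$. Moreover
\[
(1+q^{-1/2}pX)W_0=Y^{-1}SYW_0\subseteq Y'^{-1}W_0 .
\]
Let $W'=\bigcup_jY'^{j}W_0$, and let $H_0'$ be its completion for the filtration by the spaces $Y'^{-j}W_0$. Then $H'_0$ is an end of direction $-n_0$ whose position at $0$ is $1/p$, and $W'\subseteq H_0'\oplus H^*$ is a system. In any system $\sum m_\ell n_\ell=0$, because $X$ and $Y$ preserve the index. This gives the value of $m_0'$.

Suppose that $v_0=0$. Then $\tau(v)$ and $\tau'(v')$ are both computed from $W_0\subseteq H^*$. They differ only through the volume forms on the ends with $n_\ell=\pm n_0$. On such an end, the basis of $\gr^j$ transported by $Y'$ is $\gamma_j$ times the one transported by $Y$, where
\[
\gamma_j/\gamma_{j-1}=S_j^{-1}\quad(n_\ell=n_0),\qquad
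\gamma_j/\gamma_{j-1}=S_{j-1}\quad(n_\ell=-n_0).
\]
The determinant is multiplied by $f(v_\ell)=\prod_{u_\ell\le j<v_\ell}\gamma_j^{-m_\ell}$. In the two cases, $f(j+1)f(j-1)/f(j)^2$ equals $(1-p/p_\ell(j))^{m_\ell}$ and $(1-p\,p_\ell(j))^{-m_\ell}$. This proves (\ref{shuffleeq}) for $v_0=0$.

Finally, translating $v$ by $(b_\ell)$ increases $v_0$ by one, translates $v'$ by $(b_\ell')$, and fixes the arguments of $\sH$. So the general case follows from (\ref{transl}).
\end{proof}

We say that the new system is obtained by \emph{flipping} the end $0$.

Put $\mathbf n_1=(1,0)$ and $\mathbf n_2=(0,1)$. Put $\mathbf n_3=(-1,-1)$ if $r=3$, and $\mathbf n_3=(-1,0)$, $\mathbf n_4=(0,-1)$ if $r=4$. A system is \emph{standard} if the following hold.
\begin{itemize}
\item Its ends have positive multiplicities and form $r$ families, each of total multiplicity $d$, with directions $\mathbf n_1,\dots,\mathbf n_r$ up to $SL_2(\Z)$.
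\item Every product of $r$ positions, one from each family, lies in $G$.
\item If $r=4$, the product of a position in family $2$ and one in family $4$ lies in $z^{-1}G$.
\end{itemize}
Write $p_\ell(0)=c_\ell(1+\xi_\ell\eps+\cdots)$ with $c_\ell,\xi_\ell\in K$. The system is \emph{generic} if the rational linear relations among the $\xi_\ell$ are exactly the multiples of $\sum m_\ell\xi_\ell=0$. Flipping an end, or discarding an end of multiplicity zero, preserves genericity.

The choices in the recursion (\ref{algorithm}) involve only the multiplicities. When it terminates, it therefore gives
\[
F_q(\lambda)=\prod_j\Hf_q(L_j(\lambda))^{e_j}
\]
for certain integral linear forms $L_j$. These forms do not change if we add a constant to each family, provided that the $r$ constants have sum zero. Let $p^{L_j}$ be the monomial in the positions whose exponents are the coefficients of $L_j$.

\begin{lem}\label{katz}
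Suppose that a generic standard system satisfies (\ref{rigid}) and that $\tau$ is not identically zero. Then the recursion terminates, and $\tau\simeq\prod_j\sH(p^{L_j})^{e_j}$.
\end{lem}

\begin{proof}
We use induction on $d$. If $d=1$ and $r=3$, the translations in (\ref{transl}) act transitively on the balanced vectors, so $\tau\simeq1$. If $d=1$ and $r=4$, flip the end in family $2$. The factor in (\ref{shuffleeq}) is $\simeq1$ and the new end has multiplicity zero, so the same argument applies to the remaining three ends.

Let $d>1$. Let $s_i$ be the position of the $i$th pivot, and put $\Theta=s_1\cdots s_r$. If $r=3$, put $s_4=1$ and ignore all references to family $4$. Write
\[
A_i=\prod_\ell\sH(p_\ell/s_i)^{m_\ell},\qquad B_i=\prod_\ell\sH(\Theta p_\ell/s_i)^{m_\ell},
\]
where $\ell$ runs over the ends in family $i$ other than the pivot. By (\ref{rigid}), some family has at least two ends. Genericity then shows that neither $\Theta$ nor any of these arguments lies in $q^\Z$. All other arguments of $\sH$ that arise below lie in $z^{\pm1}G$ and can be ignored. We flip in three stages.

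\emph{Stage 1.} Flip the pivots of families $2$ and $4$. This multiplies $\tau$ by $A_2A_4$, and creates ends $\bar2$ and $\bar4$ with positions $1/s_2$, $1/s_4$ and multiplicities $d-m_2$, $d-m_4$. The positions in families $1$ and $3$ are multiplied by $s_4$ and $s_2$. These two families now have opposite directions $n$ and $-n$, with $\det(n,\mathbf n_2)=1$. The total multiplicity in each of the directions $\pm\mathbf n_2$ is $m_1+m_3-k$.

\emph{Stage 2.} Flip the pivot of family $1$. This multiplies $\tau$ by $A_1B_3^{-1}\sH(\Theta)^{-m_3}$. The new end has direction $-n$, position $1/(s_1s_4)$ and multiplicity $m_3-k$, and we assign it to family $3$. Next flip the pivot of family $3$. This multiplies $\tau$ by $A_3B_1^{-1}\sH(\Theta)^{m_3-k}$. The new end has direction $n$, position $1/(s_2s_3)$ and multiplicity $m_1-k$, and we assign it to family $1$. During this stage the directions $\mathbf n_2$ and $-\mathbf n_2$ become $\mathbf n_2+n$ and $-\mathbf n_2-n$, and the corresponding positions are multiplied by $s_1s_4$ and $s_2s_3$.

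\emph{Stage 3.} Flip $\bar2$ and then $\bar4$, whose positions are now $s_3$ and $s_1$. This multiplies $\tau$ by $B_2^{-1}B_4^{-1}$. It adds ends of multiplicities $m_2-k$ and $m_4-k$ to families $2$ and $4$.

In particular, all $m_i-k\ge0$. The final directions are $-\mathbf n_2,\ \mathbf n_2+n,\ -n$ if $r=3$, and $-\mathbf n_2,\ \mathbf n_2+n,\ \mathbf n_2,\ -\mathbf n_2-n$ if $r=4$. The positions in the successive families have been multiplied by
\[
s_3,\ s_1,\ s_2\quad(r=3),\qquad s_3s_4,\ s_1s_4,\ s_1s_2,\ s_2s_3\quad(r=4),
\]
and the position of each pivot has also been divided by $\Theta$. The displayed factors have product $\Theta^{r-2}$. After discarding ends of multiplicity zero, we have a generic standard system. Its positions are those prescribed for $\lambda'$, up to factors that do not affect the monomials $p^{L_j}$. Its function $\tau'$ satisfies
\[
\tau\simeq\sH(\Theta)^k\prod_{i=1}^r\frac{B_i}{A_i}\cdot\tau' ,
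\]
which is the recursion (\ref{algorithm}).
\end{proof}

\medskip

The determinant $Z$ comes from a system over the field $K$. Let $X$ and $Y$ act on $\cP$ by
\[
Xf=xf,\qquad Yf=\frac{1-x}{1-zqx}\,f(qx),
\]
with the denominator omitted if $r=3$. Then $X\cP(y)=\cP(y+\mathbf e_1-\mathbf e_3)$ and $Y\cP(y)=\cP(y+\mathbf e_2-\mathbf e_r)$. The completion $\widehat\cP_i$ of $\cP\otimes K$ for its $i$th filtration is an end of direction $\mathbf n_i$. Computing leading terms shows that its position at $j$ is $z_iq^j$, where $z_1=z_2=-q^{-1/2}$ and
\[
z_3=q\quad(r=3),\qquad z_3=-zq^{3/2},\quad z_4=-z^{-1}q^{-1/2}\quad(r=4).
\]
In both cases $z_1\cdots z_r=1$. The ends $H_\ell=E_\ell\otimes\widehat\cP_i$ and the space $W=V\otimes\cP\otimes K$ form a system with $\tau=Z$. The Shuffling Lemma does not apply to it, because the ratios of its positions are powers of $q$. We therefore deform it.

\begin{lem}\label{deform}
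Under the hypotheses of Theorem \ref{detthm}, there is a generic standard system with multiplicities $m_\ell$ and positions $z_iq^{v_\ell}e^{\eps\xi_\ell}$ such that, for every $n\ge0$, the ratio $\tau(n\lambda)/\tau(0)$ lies in $K[[\eps]]$ and has constant term $Z(n\lambda)$, up to a unit of $\cO$.
\end{lem}

\begin{proof}
In this proof, adding $\mathbf e_i$ to a vector means adding $1$ to all its entries in family $i$. Put $v=\lambda-\mathbf e_3$. As $\rho_\lambda$ is bijective over $K$, the kernel of $\rho_u$ has dimension $-\sum m_\ell u_\ell$ for all $u\le\lambda$. Let $w=(w_1,\dots,w_d)$ be a basis of $\ker\rho_v$.

\emph{A presentation of $W$.} We claim that $\ker\rho_{v+\mathbf e_i}=0$ for each $i$. For $r=3$, and for $i=1,3$ when $r=4$, this follows from $\ker\rho_\lambda=0$ by applying $X$ or $Y$. For $r=4$ and $i=2$, apply $f\mapsto(1-x)f(qx)$ and then the automorphism $z\mapsto z/q$. The case $i=4$ follows by applying $Y^{-1}$. Consequently $w$ projects to a basis of $\bigoplus_{\ell\text{ in family }i}\gr^{v_\ell}H_\ell$ for every $i$.

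Let $(M_1,\dots,M_r)$ be $(1,X,Y)$ or $(1,X,XY,Y)$, with indices modulo $r$. In family $i$, the monomials $M_{i-1}$ and $M_i$ shift the filtration equally, and the others shift it by one more. The $rd$ vectors $M_kw_j$ lie in $\ker\rho_{v-\mathbf e_3}$ if $r=3$, and in $\ker\rho_{v-\mathbf e_3-\mathbf e_4}$ if $r=4$. This space has dimension $(r-1)d$, so there are at least $d$ independent relations $\sum_k(M_kw)\beta_k=0$ with $\beta_k\in K^d$. The leading terms in family $i$ show that $\beta_{i-1}=0$ if and only if $\beta_i=0$. Hence there are matrices $\Gamma_k\in GL_d(K)$ with
\begin{equation}\label{present}
\sum_{k=1}^r(M_kw)\,\Gamma_k=0 .
\end{equation}
Put $g_i=\Gamma_i\Gamma_{i-1}^{-1}$, so that $g_r\cdots g_1=1$.

\emph{Formal solutions.} Fix $i$ and a basis of $V$ adapted to the $E_\ell$ in family $i$. Then $w$ becomes a $d\times d$ matrix, whose rows are solutions of (\ref{present}) in $\widehat\cP_i^{\,d}$. The rows belonging to $E_\ell$ have order $v_\ell$, and the leading coefficients of the $d$ rows are independent. Let $M_i^{-1}M_{i-1}$ act on $\gr^j\widehat\cP_i$ as $\gamma q^j$. For a row vector $f$ with coefficients $f_j\in K^d$, equation (\ref{present}) is a recursion
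\begin{equation}\label{formal}
f_j\,(\gamma q^j+g_i)=\text{a linear expression in the $f_{j'}$ with $j'<j$}.
\end{equation}
So $g_i$ is diagonalizable, with eigenvalues $-\gamma q^{v_\ell}$ of multiplicities $m_\ell$. Subtracting rows of $w$ to cancel successive leading terms gives the following fact.
\begin{quote}
$(*)$ If $f$ satisfies (\ref{formal}) for all $j<J$, where $J\le\infty$, then $f$ agrees below order $J$ with a linear combination of those rows of $w$ whose order is at least that of $f$.
\end{quote}

\emph{Deforming the matrices.} Suppose that $C$ commutes with all the $g_i$. Then $\Gamma_k^{-1}C\Gamma_k$ does not depend on $k$, so $wC$ satisfies (\ref{present}). By $(*)$, we have $wC=\phi w$ for an endomorphism $\phi$ of $V\otimes K$ that preserves the $i$th filtration. The rows of $w$ are independent, so $\phi$ is the same for all $i$. By hypothesis (2), $\phi$ is a scalar, and hence so is $C$.

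It follows that the map $GL_d^{\,r}\to SL_d$ given by $(h_i)\mapsto(h_rg_rh_r^{-1})\cdots(h_1g_1h_1^{-1})$ has surjective differential at the identity. Indeed, under the trace form, the orthogonal complement of the image is the common centralizer of the $g_i$. Choose $\xi_\ell\in K$ whose only rational relation is $\sum m_\ell\xi_\ell=0$. Multiplying the eigenvalue indexed by $\ell$ by $e^{\eps\xi_\ell}$ preserves $\prod\det g_i=1$. By Hensel's lemma there are matrices $g_i^\eps\equiv g_i\pmod\eps$, diagonalizable over $K[[\eps]]$ with these new eigenvalues, such that $g_r^\eps\cdots g_1^\eps=1$. Define $\Gamma_1^\eps=\Gamma_1$ and $\Gamma_i^\eps=g_i^\eps\Gamma_{i-1}^\eps$.

\emph{Deforming the solutions.} Extend $H_\ell$ to an end over $\K$. Rescale $X$ and $Y$ on it by elements of $1+\eps K[[\eps]]$, so that its position is multiplied by $e^{\eps\xi_\ell}$. For each row of $w$ belonging to $E_\ell$, we solve the deformed recursion, whose left side is $f_j(\gamma q^je^{\eps\xi_\ell}+g_i^\eps)$.

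At $j=v_\ell$ we start with an eigenvector that lifts the leading coefficient of the row. For larger $j$ the matrix is invertible over $K[[\eps]]$, unless $j=v_{\ell'}$ for another $\ell'$ in the family. In that case it acts on one eigenspace as $\eps$ times a unit, since $\xi_\ell\ne\xi_{\ell'}$. By $(*)$, the recursion can be continued modulo $\eps$, so the corresponding component of the right side is divisible by $\eps$. We thus obtain a solution with coefficients in $K[[\eps]]$. By $(*)$ again, its reduction modulo $\eps$ is the given row plus a combination of rows with $\lambda_{\ell'}>\lambda_\ell$.

Doing this for all families gives $d$ vectors $w^\eps$ in the sum of the deformed ends, with $\sum_k(M_kw^\eps)\Gamma_k^\eps=0$.

\emph{The deformed system.} Let $\Pi_N$ be the polygon in $\Z^2$ defined by $\langle\mathbf n_i,\cdot\rangle\ge-N$ for all $i$. Let $W_N$ be spanned by the $X^\alpha Y^\beta w^\eps$ with $(\alpha,\beta)\in\Pi_N$. Each translate of the exponent set of $M_1,\dots,M_r$ inside $\Pi_N$ gives $d$ relations, and these are independent because $\Gamma_1^\eps$ is invertible. Counting lattice points gives $\dim W_N\le d(rN+1)$.

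For each $1\le k\le N$, choose one lattice point in the interior of each side of $\Pi_k$. Apply the corresponding $rN$ monomials to $w^\eps$, and include $w^\eps$ itself. The leading terms show that these $d(rN+1)$ vectors map to a basis of $\bigoplus_\ell H_\ell^{v_\ell-N}/H_\ell^{\lambda_\ell}$. So they form a basis of $W_N$, and $\rho_\lambda$ is bijective on $\bigcup_NW_N$. This union is therefore a generic standard system, in which $\ker\rho_{v-N}=W_N$.

Given $n\ge0$, take $N$ large and compute $\tau(n\lambda)$ and $\tau(0)$ in this basis. The matrix entries lie in $K[[\eps]]$. Modulo $\eps$, each matrix differs from the one built in the same way from $w$ only by adding multiples of rows indexed by $(\ell',j)$ to rows indexed by $(\ell,j)$, where $\lambda_{\ell'}>\lambda_\ell$. The added rows are zero or belong to the matrix, because $j<n\lambda_\ell\le n\lambda_{\ell'}$. The two determinants built from $w$ have ratio $Z(n\lambda)/Z(0)$, and the lemma follows.
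\end{proof}

\begin{lem}\label{roots}
Specialize $\cO$ to a field in which $q$ has finite order $N$. Then $Z(N\lambda)$ vanishes at $(q,z)$ if and only if $Z(\lambda)$ vanishes at $(1,z^N)$.
\end{lem}

\begin{proof}
We have $(x;q)_{Nj}=(1-x^N)^j$ and $(zx;q^{-1})_{Nj}=(1-z^Nx^N)^j$. So $\cP(Ny)$ consists of the sums $\sum_{s=0}^{N-1}x^sf_s(x^N)$, where each $f_s$ lies in the space $\cP(y)$ for the parameters $(1,z^N)$. Hence $\rho_{N\lambda}$ is a direct sum of $N$ copies of the map $\rho_\lambda$ for those parameters.
\end{proof}

\begin{proof}[Proof of Theorem \ref{detthm}]
Apply Lemma \ref{katz} to the system of Lemma \ref{deform}. At $v=n\lambda$, the monomial $p^{L_j}$ equals $q^{nL_j(\lambda)}u$ for some $u\ne1$ in $1+\eps K[[\eps]]$. As $\sH(1/s)\simeq\sH(s)$, we may assume that $L_j(\lambda)\ge0$. For $k\ge0$ we may take $\sH(q^ku)=\prod_{i=1}^{k-1}(1-q^iu)^{k-i}$, which equals $\Hf_q(k)$ up to $U$. Thus $\tau(n\lambda)/\tau(0)=c^nF_q(n\lambda)$ up to $U$, for some $c\in\K^\times$. The case $n=1$ shows that we may take $c=Z(\lambda)/F_q(\lambda)$. Setting $\eps=0$, we obtain
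\begin{equation}\label{ray}
Z(n\lambda)\in\cO^\times\cdot c^nF_q(n\lambda)\qquad(n\ge0).
\end{equation}
It remains to show that $c$ has order zero at each prime $P$ of $\cO$ other than a prime number.

\emph{Cyclotomic polynomials.} The order of $\Hf_q(Nk)$ at the $N$th cyclotomic polynomial $\Phi_N$ is $N\binom{|k|}2$. So the order of $F_q(N\lambda)$ at $\Phi_N$ is $N\omega$, where $\omega$ is the order of $F_q(\lambda)$ at $\Phi_1$. By Lemma \ref{roots} and hypothesis (3), $Z(N\lambda)$ has order zero at $\Phi_N$. By (\ref{ray}), $c$ has order $-\omega$ at \emph{every} $\Phi_N$. As $c$ is a rational function, $\omega=0$. Since $F_q$ has only cyclotomic factors, it also follows that $c\in\cO$.

\emph{Other polynomials in $q$.} Suppose that a nonconstant, noncyclotomic prime $P\in\Z[q]$ divides $c$. By (\ref{ray}), it divides $Z(n\lambda)$ for all $n\ge1$. Modulo a large prime number, $P$ has a nonzero root, necessarily of finite order $N$, while $Z(\lambda)$ remains nonzero at $q=1$. This contradicts Lemma \ref{roots}, applied with $z$ an indeterminate. The proof is now complete for $r=3$.

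\emph{Polynomials involving $z$.} Let $\zeta\in\C$ have order $N$, and let $z^N\ne0,1$. By (\ref{ray}) and Lemma \ref{roots}, $c(\zeta,z)=0$ if and only if $c(1,z^N)=0$. The number of these zeros of $c(\zeta,\cdot)$ is bounded independently of $N$. Therefore $c(1,\cdot)$ has no zero outside $\{0,1\}$.

So if a prime $P$ involving $z$ divides $c$, then all nonzero roots of $P(\zeta,\cdot)$ are $N$th roots of unity. The curve $P=0$ then has infinitely many points whose coordinates are roots of unity. By the theorem of Ihara, Serre and Tate \cite{Lang}, such a polynomial has a factor $z^aq^b-\eta$ with $\eta$ a root of unity; here we can take $a>0$. The case $N=1$ forces $a=1$ and $\eta=1$. But $zq^b-1$ is a unit of $\cO$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{lozenge} and \ref{domino}]
The inequalities follow from Lemma \ref{brick} and (\ref{ineq}). If $R$ is rigid and has a tiling, then Lemmas \ref{brick} and \ref{kast} verify the hypotheses of Theorem \ref{detthm}.

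For lozenges, $\M_q(R)$ and $F_q(\lambda)$ therefore agree up to a constant and a power of $q$. Both have constant term $1$, since the lowest tiling is unique \cite{Thu}. So they are equal. The result is palindromic, so the direction in which volume is measured does not matter.

For dominoes, we get the stated formula up to a rational constant. The exponents $b_j$ are nonnegative, because $\M_{q,t}(R)$ is a Laurent polynomial and $F_q$ does not involve $t$. At $t=q^{-1/2}$, every flip that raises the height function multiplies the weight by $q^{1/2}$. The uniqueness of the lowest tiling then shows that the constant is $1$. Finally, $\sum b_j$ is the difference between the highest and lowest degrees in $t$, which is $b$.
\end{proof}

\section{Known formulas, more remarks, and future directions}\label{last}

(1). The table lists the regions mentioned in the Introduction, with generic side lengths and with forced tiles removed. Each satisfies (\ref{rigid}), so each is enumerated by (\ref{algorithm}).
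\[
\begin{array}{lcl}
\text{Region} & d & \text{Multiplicities}\\ \hline
\text{hexagon \cite{Mac}} & 2 & 11,\ 11,\ 11\\
\text{dented semihexagon \cite{CLP}} & \text{any} & (d-1)1,\ 1^d,\ 1^d\\
\text{hexagon with a bowtie \cite{CK}} & 4 & 211,\ 211,\ 211\\
\text{hexagon with a shamrock \cite{LaiSham}} & 6 & 321,\ 3111,\ 3111\\
\text{hexagon with three bowties \cite{LaiBow}} & 8 & 4211,\ 4211,\ 4211\\
\text{hexagon with two ferns \cite{CL}} & \text{any} & (d-2)11,\text{ and $d-2$ double oblique lines}\\
\text{Aztec diamond \cite{EKLP}} & 1 & 1,\ 1,\ 1,\ 1\\
\text{cruciform region \cite{Ciu}} & 3 & 21,\ 21,\ 21,\ 21
\end{array}
\]
For the Aztec diamond of order $n$ we have $F_q=1$ and $b=\binom{n+1}2$, which gives the count $2^{n(n+1)/2}$. The region of Corollary \ref{newcor} has the same multiplicities as the hexagon with a shamrock, but its lines come in a different order.

\medskip

(2). Rigidity cannot simply be dropped. Take the regular hexagon of side $2$ and remove the lozenge that fills one of its corners. Then $d=3$ and $\sum m_\ell^2=9$, so the region misses the bound by one collinear pair. Up to reversal, its generating function is
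\[
1+2q+3q^2+3q^3+3q^4+q^5+q^6 .
\]
This is not palindromic, so it is not a product of cyclotomic polynomials.

We conjecture the following converse of Theorem \ref{lozenge}. Suppose that every lozenge inside a reduced region $R$ occurs in some tiling, and that the volume generating function of every dilation of $R$ is a product of cyclotomic polynomials. Then $R$ is rigid. Together with Theorem \ref{lozenge}, this would give the characterization asked for in \cite[Problem 2]{LaiProb}.

\medskip

(3). Regions with interior holes, such as the cored hexagons of \cite{CEKZ} and the general doubly-dented hexagons of \cite{LR}, lie outside our theorems. Lemma \ref{shuffle}, however, does not require rigidity. It would be interesting to derive the known shuffling theorems from it, and to find a version of the criterion for symmetry classes of tilings.

\end{document}
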